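# Ball averages on finitely generated groups: intermediate growth, arbitrary word metrics, and all critical exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group of intermediate growth on which, for every word metric, the Hardy–Littlewood maximal operator fails to be of weak type $(p,p)$ for all $p<\infty$. The pointwise ergodic theorem for its balls fails in every free action, even for indicator functions. We also determine all possible ranges of strong and weak type exponents on Cayley graphs, and show that weak type $(1,1)$ depends on the generating set. Finally, we answer a question of Fujiwara on lamplighter and Baumslag–Solitar groups.

## 1. Introduction

Let $G$ be a group with a finite symmetric generating set $S$, and let $B_n$ be the ball of radius $n$ about the identity. Put
$$A_nf(g)=\frac1{|B_n|}\sum_{h\in B_n}f(gh),\qquad Mf=\sup_{n\ge0}A_n|f|.$$
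When $G$ acts on a space $Y$, we also write $A_nf(y)=|B_n|^{-1}\sum_{h\in B_n}f(hy)$.

### Previous results

For groups of polynomial growth, $M$ is of weak type $(1,1)$ and the averages $A_n$ satisfy the pointwise ergodic theorem. See Nevo's survey [N], which formulates the general ball averaging problem in §4.3 and discusses non-amenable counterexamples to convergence in Remark 10.9.

Weak type $(1,1)$ also holds on regular trees [RT, NT], and for every word metric on a non-elementary hyperbolic group (Fujiwara and Nevo [FN]). About intermediate growth, Fujiwara and Nevo write: "We are not aware of any results on the Hardy-Littlewood maximal operator in this set-up."

The first counterexamples to weak type $(1,1)$ on Cayley graphs are due to Fujiwara [F]. For one particular word metric on each of $C_2\wr\mathbb Z$ and $BS(1,q)$, he showed that $M$ is not of weak type $(p,p)$ for any $p<\infty$. He left open whether this holds for every generating set. These groups have exponential growth.

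For general metric measure spaces, Kosz determined the possible ranges of strong and weak type exponents [K1] and the possible shapes of the Lorentz boundedness diagrams [K2].

### New results

Consider the following two properties of $(G,S)$.

**(A)** For every $\varepsilon>0$ there is a finite nonempty $E\subset G$ with $|\{M1_E\ge1-\varepsilon\}|\ge|E|/\varepsilon$. In particular, $M$ is not of weak type $(p,p)$ for any $p<\infty$.

**(B)** In every essentially free measure-preserving action of $G$ on a standard probability space, there is a measurable set $E$ with $\limsup_n A_n1_E=1$ and $\liminf_n A_n1_E=0$ almost everywhere.

**Theorem 1.** *There are $\alpha<1$ and a finitely generated group $\Gamma$ of superpolynomial growth, with $|B_n|\le\exp(Cn^\alpha)$, such that (A) and (B) hold for every finite symmetric generating set of $\Gamma$.*

Let $\mathcal P_s$ and $\mathcal P_w$ be the sets of $p\in[1,\infty]$ for which $M$ is of strong and of weak type $(p,p)$, respectively. Both contain $\infty$.

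**Theorem 2.** *The pairs $(\mathcal P_s,\mathcal P_w)$ arising from word metrics on infinite finitely generated groups are exactly:*

1. *$\mathcal P_s=\mathcal P_w=[p_0,\infty]$, with $1<p_0\le\infty$;*
2. *$\mathcal P_s=\mathcal P_w=(p_0,\infty]$, with $1\le p_0<\infty$;*
3. *$\mathcal P_s=(p_0,\infty]$ and $\mathcal P_w=[p_0,\infty]$, with $1\le p_0<\infty$.*

*Each pair occurs on a non-amenable group that also has a generating set with $\mathcal P_w=[1,\infty]$ and a generating set with $\mathcal P_w=\{\infty\}$.*

**Theorem 3.** *Properties (A) and (B) hold for every finite symmetric generating set of $C_2\wr\mathbb Z$ and of $BS(1,q)$, $q\ge2$.*

We do not decide whether some other group of intermediate growth satisfies a maximal inequality.

### Method

Theorems 1 and 2 adapt the method of [K2]. Kosz builds *test spaces* in which very unequal point masses dictate what a ball average sees. He then combines them at separated scales, so that they do not interact.

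In a Cayley graph all points have equal mass. We replace masses by the orders of finite lamp subgroups, and we combine test groups by diagonal products, as in [KP, BZ]. The device of placing non-commuting generators at distant sites comes from [BE2, BZ]. The use of a height function for lower bounds is as in [F].

In a wreath product $H\wr_XQ=(\bigoplus_XH)\rtimes Q$, we write $[h]_i$ for the element $h$ placed at the site $i$. Right multiplication of $(f,q)$ by $[h]_i$ multiplies $f(qi)$ on the right by $h$. The *diagonal product* of groups with identically labelled generators is the subgroup of their direct product generated by the tuples of corresponding generators.

## 2. A criterion for (A) and (B)

Let $D_\infty$ be the group of maps $u\mapsto\pm u+z$ of $\mathbb Z$. For $g=((g_i),q)\in D_\infty\wr_X\mathrm{Sym}(X)$, put $z_i(g)=g_i(0)$ and $z(g)=(z_i(g))_{i\in X}$.

**Lemma 4.** *Let $G$ be amenable. Suppose that for arbitrarily large $j$, with $K=j^2$, there are an integer $N\ge1$, a finite nonempty set $X$, a homomorphism $G\to D_\infty\wr_X\mathrm{Sym}(X)$ and radii $n_1,\dots,n_K\ge j$ with the following property. For each $r$, the proportion of pairs $(g,i)\in B_{n_r}\times X$ satisfying*
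$$\big||z_i(g)|-rN\big|>N$$
*is at most $K^{-2}$. Then (A) and (B) hold.*

*Proof.* The group acts on $\Omega=X\times\mathbb Z/KN\mathbb Z$ by $g(i,u)=(qi,g_{qi}(u))$.

Let $E_0\subset\mathbb Z/K\mathbb Z$ be the image of $\{-j,\dots,j\}\cup j\mathbb Z$. It is symmetric, has at most $4j$ elements, and satisfies $E_0+E_0=\mathbb Z/K\mathbb Z$. Let $E$ consist of the points $(i,u)$ with $u$ within distance $2N$ of $NE_0$. Its density in $\Omega$ is at most $20/j$.

Given $u$, choose $v$ with $|u-vN|\le N$, and write $2v\equiv e+e'$ with $e,e'\in E_0$. Choose $r\in\{1,\dots,K\}$ congruent to $e-v$. Then all four residues $\pm v\pm r$ lie in $E_0$. Hence $g(i,u)\in E$ whenever $\big||z_{qi}(g)|-rN\big|\le N$. Markov's inequality and a union bound over $r$ give
$$\max_rA_{n_r}1_E\ge1-1/j\quad\text{outside a set $E'\subset\Omega$ of density at most }1/j.\tag{1}$$

Let $n=\max_r n_r$. Choose a finite nonempty $\Phi\subset G$ with $|\Phi B_n|\le2|\Phi|$. For $\omega\in\Omega$ put $E_\omega=\{g\in\Phi B_n:g^{-1}\omega\in E\}$. If $g\in\Phi$, then $A_{n_r}1_{E_\omega}(g)=A_{n_r}1_E(g^{-1}\omega)$. Therefore
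$$\sum_\omega|E_\omega|\le\frac{40}j|\Phi||\Omega|,\qquad \sum_\omega|\{M1_{E_\omega}\ge1-1/j\}|\ge(1-1/j)|\Phi||\Omega|.$$
This proves (A).

Now let $G$ act freely on $(Y,\mu)$. The orbit relation is hyperfinite modulo null sets [OW]. So it has a measurable subrelation with finite classes such that $B_ny$ lies in the class of $y$, for all $y$ outside a set of measure at most $1/j$. Select measurably a point $\tau(y)$ in each class and write $y=c(y)\tau(y)$ with $c(y)\in G$.

The map $\pi_\omega(y)=c(y)\omega$ satisfies $\pi_\omega(gy)=g\pi_\omega(y)$ for those $y$ and all $g\in B_n$. Averaging over $\omega$, we find one with $\mu(\pi_\omega^{-1}(E\cup E'))\le21/j$. By (1), the set $F=\pi_\omega^{-1}(E)$ has measure at most $21/j$, and $\max_rA_{n_r}1_F\ge1-1/j$ outside a set of measure at most $22/j$.

For each $l$, the condition
$$\mu\Big\{\sup_{n\ge l}A_n1_F>1-1/l\Big\}>1-1/l$$
defines an open family of sets $F$ in the measure algebra. This family is dense, since we may add one of the small sets just constructed to any given set. By Baire's theorem, a generic set and its complement satisfy all these conditions. This proves (B). ∎

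## 3. Proof of Theorem 1

### 3.1. The base group

Let $\mathfrak G=\langle a,b,c,d\rangle$ be the first Grigorchuk group, acting on the binary tree. Here $a$ flips the first letter, and $b=(a,c)$, $c=(a,d)$, $d=(1,b)$. We use these standard facts [H, Chapter VIII].

* The group has superpolynomial growth and is transitive on each level $X_m=\{0,1\}^m$.
* The elements $b,c,d$ fix the ray $\xi=1^\infty$.
* The first-level sections of an element of length $n$ have length at most $\lceil n/2\rceil$.
* Some finite-index subgroup $\mathfrak K$ contains $\mathfrak K\times\mathfrak K$, acting on the two subtrees, with finite index.

Let $\mathfrak G_m$ be the image of $\mathfrak G$ in $\mathrm{Sym}(X_m)$. By the last fact, the diameters $\delta_m$ of the images of $\mathfrak K$ satisfy $\delta_{m+1}\le C(1+\delta_m)$. We may therefore fix an integer $\nu\ge3$ with $\operatorname{diam}\mathfrak G_m\le2^{(\nu-1)m}$ for all $m\ge1$.

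Let
$$W=(\mathbb Z\times C_2\times C_2)\wr_{\mathfrak G\xi}\mathfrak G.$$
Its *standard generators* are $a,b,c,d$ and the generators $v,x,y$ of the three cyclic factors, placed at $\xi$. Bartholdi and Erschler [BE1, Lemma 5.1] show that $W$ has growth $\exp(n^{\alpha_0}\log n)$, where $\alpha_0\approx0.7674$. We need only
$$\log|B_n(W)|\le Cn^{4/5}.\tag{2}$$

### 3.2. The test groups

For $j\ge3$ set
$$m=j!,\qquad k=k_j=2^m,\qquad K=j^2,\qquad N=k^{\nu+17}.$$
Let $p_1,\dots,p_K$ be the first $K$ primes and let $P$ be their product. Then $P\le2^{K^2}=k^{o(1)}$ as $j\to\infty$.

Define
$$U=\bigoplus_{r=1}^K(\mathbb Z/p_r\mathbb Z)^{\mathbb Z/rN\mathbb Z}.$$
For $u\in\mathbb Z$, let $v_u\in U$ have as its $r$th component the indicator of $u\bmod rN$. The primes are distinct, so for an interval $I$ of $s$ integers the subgroup $U_I=\langle v_u:u\in I\rangle$ has order $e^{\psi(s)}$, where
$$\psi(s)=\sum_{r=1}^K\min(s,rN)\log p_r.$$
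These orders play the role of Kosz's masses. The corners of $\psi$ will force concentration at the distances $rN$.

The group $D_\infty$ is generated by $x(u)=-u$ and $y(u)=1-u$. It acts on $U$ by permuting coordinates. Put
$$T_j=(U\rtimes D_\infty)\wr_{X_m}\mathfrak G_m.$$
With $\xi_m=1^m$ and $\zeta_m=1^{m-1}0$, its standard generators are $a,b,c,d$ and
$$v=[v_0]_{\xi_m},\qquad x=[x]_{\xi_m},\qquad y=[y]_{\zeta_m}.$$

**Let $\Gamma$ be the diagonal product of $W$ and all the $T_j$, $j\ge3$.**

The group $T_j$ maps onto
$$\Pi=D_\infty\wr_{X_m}\mathfrak G_m=\mathbb Z^k\rtimes\Sigma,$$
where $\Sigma=\{\pm1\}\wr_{X_m}\mathfrak G_m$ acts by signed permutations. The vector $z(g)$ is the translation part of $g$. In particular, $\|z(g)\|_1$ is subadditive.

**Lemma 5.** *Let $w$ be a word of length at most $k/4$ in the standard generators. If $w$ is trivial in $W$, then it is trivial in $T_j$. In all cases, $\|z(w)\|_1\le Ck^{4/5}$.*

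*Proof.* Suppose $g\in\mathfrak G$ has length at most $2^{m-2}$ and fixes $1^{m-1}$. Its section at $1^{m-2}$ has length at most one and is not $a$. Hence $g$ fixes $\xi$.

Let $q,q'\in\mathfrak G$ be the images of two prefixes of $w$. If $q\xi=q'\xi$, then $q\xi_m=q'\xi_m$ and $q\zeta_m=q'\zeta_m$. Otherwise, by the previous paragraph, the pairs $\{q\xi_m,q\zeta_m\}$ and $\{q'\xi_m,q'\zeta_m\}$ are disjoint.

The elements $v_0$ and $x$ commute. So if $w$ has the value $v^lx^\beta y^\gamma$ at $q\xi$ in $W$, its values in $T_j$ at $q\xi_m$ and $q\zeta_m$ are $v_0^lx^\beta$ and $y^\gamma$. Its values at all other sites are trivial. This proves the first claim.

It also shows that $\|z(w)\|_1$ is the number of sites where the $y$-lamp of $w$ is lit in $W$. Deleting the letters $y$ that act on any chosen subset of these sites gives $2^{\|z(w)\|_1}$ distinct elements of $B_{k/4}(W)$. Now apply (2). ∎

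**The growth of $\Gamma$.** Since $\Gamma$ maps onto $\mathfrak G$, its growth is superpolynomial.

By Lemma 5, an element of standard length at most $n$ is determined by its images in $W$ and in the $O(\log n)$ groups $T_j$ with $k_j<8n$. For such $j$, Lemma 5, (2) and submultiplicativity give
$$\log|B_n(T_j)|\le\lceil8n/k\rceil\log|B_{k/8}(W)|\le Cnk^{-1/5}.$$
For all $j$ and $n\ge1$, direct counting gives
$$\log|B_n(T_j)|\le k\log|U|+\log|\Sigma|+k\log(2n+1)\le Ck^{\nu+19}\log(2n+1).\tag{3}$$
Use (3) when $k^{\nu+19}\le\sqrt n$, and the preceding bound otherwise. This gives $\log|B_n(\Gamma)|\le Cn^\alpha$ for some $\alpha<1$. In particular, $\Gamma$ is amenable.

### 3.3. The cost of translations

Fix any finite symmetric generating set $S$ of $\Gamma$, and write each element of $S$ as a fixed standard word. From now on, lengths and balls refer to $S$, implicit constants may depend on $S$, and $j$ is sufficiently large.

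The Schreier graph on $X_m$ is connected, so a sign change at one site has standard length less than $2k$. Every element of $\Sigma$ thus has standard length at most $2k^2+k^{\nu-1}$, and hence $S$-length at most $\Delta=k^\nu$. Put
$$\ell=k\Delta,\qquad \phi(n)=\max_{g\in B_n}\|z(g)\|_1,\qquad \rho=\lim_n\frac{\phi(n)}n=\inf_n\frac{\phi(n)}n.$$
The last equality is Fekete's lemma.

**Lemma 6.**

1. *$k^{-2}\le\rho\le k^{-1/6}$.*
2. *$\phi(\ell)\le(1+1/k)\rho\ell$.*
3. *For every $t\ge N$, some translation in $\Pi$ of length at most $(1+4/k)tk/\rho$ has all coordinates greater than $t$.*

*Proof.* The element $[yx]_{\zeta_m}$ is a unit translation of length $O(k)$. Its powers give the lower bound for $\rho$. Lemma 5 gives $\phi(n)=O(k^{4/5})$ for some $n\asymp k$, which gives the upper bound.

Choose $g\in B_\ell$ with $\|z(g)\|_1=\phi(\ell)$. Translation by $z(g)$ has length at most $\ell+\Delta$. Its powers give $\rho\ge\phi(\ell)/(\ell+\Delta)$, proving part 2.

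Let $z^+=(|z_i(g)|)_i$. Each translation $qz^+$, $q\in\mathfrak G_m$, lies in $\Sigma g\Sigma$, so it has length at most $\ell+2\Delta$. By transitivity, the average of these vectors is $(\phi(\ell)/k)(1,\dots,1)$. They lie in an affine hyperplane, so Carathéodory's theorem gives
$$(t,\dots,t)=\sum_{l=1}^k\lambda_lq_lz^+,\qquad\lambda_l\ge0,\qquad\sum_l\lambda_l=\frac{tk}{\phi(\ell)}\le\frac{tk}{\rho\ell}.$$
Replace each $\lambda_l$ by $\lfloor\lambda_l\rfloor+1$. The resulting translation has all coordinates greater than $t$. Its length is at most $(1+2/k)(tk/\rho+k\ell)$. Since $k\ell\le t$ and $\rho\le1$, part 3 follows. ∎

### 3.4. A typical element of a ball

Fix $r\in\{1,\dots,K\}$ and put
$$t=rN,\qquad\eta=k^{-1/7},\qquad n=n_r=\lfloor(1+\eta)tk/\rho\rfloor.$$
Then $N\le n\le k^4N$. All estimates below are uniform in $r$.

**Proposition 7.** *All but a proportion $e^{-N}$ of the elements $g\in B_n$ satisfy*
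$$\sum_i\big||z_i(g)|-t\big|\le4k^{-1/8}tk.$$

*Proof.* Expand an $S$-word $w$ into standard letters. Let $I_i$ be the set of values of $z_i$ on the prefixes of the expanded word. It is an interval containing $0$. Put $s_i=|I_i|$.

A letter $v$ following a prefix with permutation part $q$ adds $v_{z_i}$ to the $U$-coordinate at the site $i=q\xi_m$, where $z_i$ is evaluated at that prefix. Consequently, the $i$th $U$-coordinate of $w$ lies in $U_{I_i}$.

*Step 1: a lower bound for the ball.* Take a shortest word for the translation in Lemma 6(3). The Cayley graph of $D_\infty$ is a line. Its $x$-edges join the two elements with the same value at $0$, and its $y$-edges change that value by one. Thus, for every site $i$ and every $u\in\{1,\dots,t\}$, some letter $x$ acts at $i$ while $z_i=u$.

Next to each of these $tk$ letters, insert an arbitrary power $v^l$ with $0\le l<P$. Each insertion costs $O(P)$ in $S$-length, because $s'v^ls''=(s'v^ls'^{-1})s$ when $s=s's''$. The total length is at most
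$$\big(1+4/k+O(P\rho)\big)tk/\rho\le(1+\eta)tk/\rho.$$
The resulting $U$-coordinates fill a coset of $(U_{[1,t]})^k$. Therefore
$$|B_n|\ge e^{k\psi(t)}.\tag{4}$$

*Step 2: a bound for the ranges.* Let $w$ have length at most $n$. Cut it into at most $\lceil n/\ell\rceil$ blocks of length at most $\ell$. Let $V_i$ be the total variation of $z_i$ sampled at the block endpoints.

The sampled sequence runs from $0$ to $z_i(w)$ and has diameter $s_i-O(\ell)$. Hence $2s_i-|z_i(w)|\le V_i+O(\ell)$. Also $\sum_iV_i\le\lceil n/\ell\rceil\phi(\ell)$. Lemma 6(2) gives
$$\sum_i s_i\le\sum_i\big(2s_i-|z_i(w)|\big)\le(1+1/k)\rho n+O(k\ell)\le(1+2\eta)tk.\tag{5}$$

*Step 3: unbalanced words represent few elements.* Call $w$ *unbalanced* if $\sum_i|s_i-t|>k^{-1/8}tk$.

We have $\min(s,t)=t+\frac12(s-t)-\frac12|s-t|$. Bounding the other terms of $\psi$ by their tangent lines at $t$, we obtain
$$\psi(s)\le\psi(t)+\theta(s-t)-\tfrac13|s-t|,\qquad\theta=\tfrac12\log p_r+\sum_{r'>r}\log p_{r'}\le\log P.$$
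For an unbalanced word, (5) then gives
$$\sum_i\psi(s_i)\le k\psi(t)+\big(2\eta\log P-\tfrac13k^{-1/8}\big)tk\le k\psi(t)-2N.\tag{6}$$

We count the elements of $\Gamma$ represented by unbalanced words of length at most $n$.

* There are $\exp O(k\log k)$ choices for the intervals $I_i$ and the image in $\Pi$.
* Given these, (6) leaves at most $e^{k\psi(t)-2N}$ choices for the image in $T_j$.
* By (2), there are at most $\exp O((k^4N)^{4/5})=e^{o(N)}$ choices for the image in $W$.
* By (3) and $k_{j-1}=k^{1/j}$, there are $e^{o(N)}$ choices for the images in all $T_{j'}$ with $j'<j$.
* The images in $T_{j'}$ with $j'>j$ are determined by the image in $W$. This follows from Lemma 5, since $k_{j'}\ge k^{j+1}$ and $n\le k^{\nu+21}$.

The total is at most $e^{k\psi(t)-N}$, which is at most $e^{-N}|B_n|$ by (4).

*Step 4: the remaining elements.* Every other element of $B_n$ is represented by a word with $\sum_i|s_i-t|\le k^{-1/8}tk$. For that word, (5) gives
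$$\sum_i\big(s_i-|z_i(w)|\big)\le(2\eta+k^{-1/8})tk.$$
The terms on the left are nonnegative. The triangle inequality finishes the proof. ∎

By Proposition 7, the proportion of pairs $(g,i)\in B_{n_r}\times X_m$ with $\big||z_i(g)|-rN\big|>N$ is at most
$$e^{-N}+4Kk^{-1/8}\le K^{-2}.$$
Lemma 4 now proves Theorem 1. ∎

## 4. Proof of Theorem 2

On an infinite group,
$$\|M1_{\{1\}}\|_1=1+\sum_{n\ge1}\frac{|B_n|-|B_{n-1}|}{|B_n|}=\infty.$$
So $1\notin\mathcal P_s$. Marcinkiewicz interpolation with $p=\infty$ then shows that only the listed pairs can occur. It remains to realize them.

### 4.1. Reduction to a sequence

Let $V=\langle x,y\rangle\cong C_2\times C_2$ and $L=V\wr\mathbb Z$, where $\mathbb Z=\langle t\rangle$. Use the generating set $S_L=V\{1,t,t^{-1}\}V$, and let $z:L\to\mathbb Z$ be the projection.

A walk ending at $z\ge0$ with range $[-i,z+i']$ has length at least $z+2i+2i'$. This range supports $4^{z+i+i'+1}$ lamp configurations. Summing over $z,i,i'$, and using monotone walks for the lower bound, we get
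$$4^n\le|\{g\in B_n(L):z(g)=n\}|\le|B_n(L)|\le C_04^n.\tag{7}$$
Compare [F, §2].

A *cover* is a quotient $Q$ of $V*\mathbb Z$ that is solvable of derived length at most three and through which the map $V*\mathbb Z\to L$ factors. It is a *finite cover* if $Q\to L$ has finite kernel. Give $Q$ the generating set $S_Q=V\{1,t,t^{-1}\}V$, and put
$$b_n=4^{-n}|B_n(Q)|\ge1,\qquad\epsilon_n(Q)=\frac{b_n}{b_0+\dots+b_n}.$$

Let $\Lambda=L\times Q$, generated by $S_\Lambda=S_L\times S_Q$. Its balls are products of balls, so $|B_n(\Lambda)|\asymp16^nb_n$. Let $F$ be the free product of 17 copies of $C_2$, with its natural generators $S_F$. Finally, put
$$G=\Lambda\times F,\qquad S=S_\Lambda\cup S_F.$$

**Proposition 8.** *Let $1<p<\infty$. On $(G,S)$, the operator $M$ is of strong type $(p,p)$ if and only if $\epsilon(Q)\in\ell^p$. It is of weak type $(p,p)$ if and only if $\epsilon(Q)\in\ell^{p,\infty}$. Both "only if" statements also hold for $p=1$.*

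*Proof.* Let $\sigma_l$ be the average over the sphere of radius $l$ in $F$. This sphere has $\asymp16^l$ elements, and $\|\sigma_l\|_{2\to2}\le(l+1)4^{-l}$ [FTN, Chapter II]. By interpolation, $\sum_l\|\sigma_l\|_{p\to p}<\infty$ for $1<p<\infty$.

Decomposing a ball according to the length of the $F$-coordinate gives, for $f\ge0$,
$$A_nf\asymp\sum_{l=0}^n\frac{b_{n-l}}{b_0+\dots+b_n}A^\Lambda_{n-l}\sigma_lf.$$
With $M_\epsilon f=\sup_n\epsilon_nA_n^\Lambda f$, it follows that
$$cM_\epsilon f\le Mf\le C\sum_{l\ge0}M_\epsilon\sigma_lf.$$
Since $\ell^{p,\infty}$ is normable for $p>1$, it suffices to prove the proposition for $M_\epsilon$.

Clearly $\|M_\epsilon f\|_p\le\|\epsilon\|_p\|f\|_p$. Suppose instead that $\epsilon\in\ell^{p,\infty}$ with $p>1$. Then $\sum_{\epsilon_n>s}\epsilon_n\le Cs^{1-p}$. For each $n$, split $f$ at the height $\lambda/(2\epsilon_n)$, and use that $A_n^\Lambda$ contracts $\ell^1$ and $\ell^\infty$. This gives
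$$|\{M_\epsilon f>\lambda\}|\le\frac2\lambda\sum_gf(g)\sum_{n:\,\epsilon_nf(g)>\lambda/2}\epsilon_n\le C\lambda^{-p}\|f\|_p^p.$$

For the converse, fix $J\ge1$. Since $\Lambda$ is amenable, there is a finite nonempty $\Phi\subset\Lambda$ with $|\Phi B_J(\Lambda)|\le2|\Phi|$. Partition $\Phi B_J(\Lambda)$ into sets $E_u$, $u\in\mathbb Z/J\mathbb Z$, according to the residue of the height $z$ of the $L$-coordinate. By (7),
$$M_\epsilon1_{E_{z(g)+n}}(g)\ge\epsilon_n/C_0\qquad(g\in\Phi,\ 0\le n<J).$$
Summing a strong type inequality over $u$ gives $\sum_{n<J}\epsilon_n^p\le C$. Summing a weak type inequality gives $|\{n<J:\epsilon_n>\lambda\}|\le C\lambda^{-p}$. Now let $J\to\infty$. ∎

### 4.2. Two other generating sets

Choose $R$ with $16^R\ge4|S_\Lambda|$, and generate $G$ by $S_\Lambda\cup B_R(F)$. Decomposing a ball according to the length of the $\Lambda$-coordinate gives
$$Mf\le C\sum_{l\ge0}16^{-Rl}M_Ff_l,\qquad f_l(g)=\sum_{h\in B_l(\Lambda)}|f(gh)|.$$
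Here $M_F$ is the maximal operator in the $F$-variable, which is of weak type $(1,1)$ [NT, Theorem 1.5]. Also $16^{-Rl}\|f_l\|_1\le4^{-l}\|f\|_1$. Estimating the $l$th term at the level $2^{-l-1}\lambda$ shows that $M$ is of weak type $(1,1)$.

Next generate $G$ by $B_3(\Lambda)\cup S_F$. By (7),
$$|B_n(G)|\le C\sum_{l\le n}4^{3(n-l)}|B_{3n}(Q)|16^l\le C'|B_{3n}(\Lambda)|.$$
Thus $M$ dominates a positive multiple of $M_\epsilon$, where $\epsilon$ is the indicator of $3\mathbb N$. The last paragraph of the proof of Proposition 8 gives $\mathcal P_w=\{\infty\}$.

This supplies the two additional generating sets in Theorem 2. It also realizes case 1 with $p_0=\infty$ and case 3 with $p_0=1$.

### 4.3. Adding one test group

**Lemma 9.** *Let $Q$ be a finite cover, $1<p<\infty$, and $\tau,\delta>0$. For every sufficiently large $R$ there is a finite cover $Q'$ with a generator-preserving map $Q'\to Q$, injective on $B_R(Q')$, such that*
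$$\sup_{n>R}\epsilon_n(Q')\le\delta,\qquad\tau<\Big(\sum_{n>R}\epsilon_n(Q')^p\Big)^{1/p}\le2\tau.$$

*Proof.* Let $D_8$ be the dihedral group of order eight, generated by involutions $x,y$, with centre $\langle c\rangle$. Give $T=D_8\wr\mathbb Z$ the generators $[x]_0$, $[y]_{4R+1}$ and $t$. Let
$$Z=\bigoplus_{\mathbb Z}\langle c\rangle\cong\mathbb F_2[t^{\pm1}].$$
Then $T/Z$ is isomorphic to $L$, compatibly with the generators.

For $l\ge0$, let $Q_l$ be the diagonal product of $Q$ and $T/(1+t)^lZ$. Let $Q_\infty$ be the diagonal product of $Q$ and $T$. We have $Q_0=Q$, and $Q_{l+1}\to Q_l$ has kernel of order at most two. So each $Q_l$ with $l<\infty$ is a finite cover, and
$$\epsilon_n(Q_{l+1})\le2\epsilon_n(Q_l).\tag{8}$$

In a word of length at most $2R$, the letters $x$ and $y$ act on disjoint sets of sites in $T$. If such a word is trivial in $L$, it is therefore trivial in $T$. Hence every map $Q_l\to Q$ is injective on the ball of radius $R$.

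By (7), $b_n(Q)\le C_Q$ for all $n$. Submultiplicativity gives $b_{n-i}(Q_l)\ge b_n(Q_l)/C_Q$ for $i\le R<n$. So $\epsilon_n(Q_l)\le C_Q/R\le\delta$ for all $n>R$ and all $l$, once $R$ is large. Also $\epsilon_n(Q_0)\le C_Q/(n+1)$, so for $l=0$ the tail norm in the lemma is at most $\tau$ when $R$ is large.

It remains to show that the tail norms are unbounded in $l$. Let $C_1$ be the length of $[c]_0$ in $T$. Take $4^{Ji}$ monotone words of length $Ji$ that are distinct in $L$. In each, insert $[c]_0$ after any $i$ of its letters. The resulting elements of $T$ are distinct, so
$$b_{(J+C_1)i}(Q_\infty)\ge4^{-C_1i}\binom{Ji}{i}\ge(4^{-C_1}J)^i.$$
For $J>4^{C_1}$ this grows exponentially in $i$. Since
$$b_0+\dots+b_n=\prod_{i=1}^n(1-\epsilon_i)^{-1},$$
the sequence $\epsilon_n(Q_\infty)$ does not tend to zero.

Finally, $\bigcap_l(1+t)^lZ=0$. So for each fixed $n$ we have $\epsilon_n(Q_l)=\epsilon_n(Q_\infty)$ for large $l$. The tail norms are therefore unbounded. By (8), the first $Q_l$ whose tail norm exceeds $\tau$ has the required properties. ∎

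### 4.4. Combining the test groups

Start with $Q^{(0)}=L$ and $R'_0=1$. At stage $j$, apply Lemma 9 with parameters $p_j,\tau_j,\delta_j$ and a radius $R_j>R'_{j-1}$, obtaining $Q^{(j)}$. Then choose $R'_j>R_j$ so that the $\ell^{p_j}$ norm of $\epsilon(Q^{(j)})$ exceeds $\tau_j$ on $(R_j,R'_j]$ and is at most $2^{-j}$ on $(R'_j,\infty)$.

Let $Q$ be the diagonal product of all the $Q^{(j)}$. It is a cover, and its ball of radius $R_{j+1}$ maps bijectively onto that of $Q^{(j)}$. Write $\epsilon=\epsilon(Q)$ and $u_j=\epsilon1_{(R_j,R'_j]}$. Then
$$\|u_j\|_\infty\le\delta_j,\qquad\tau_j<\|u_j\|_{p_j}\le2\tau_j,\qquad\|\epsilon1_{(R'_j,R_{j+1}]}\|_{p_j}\le2^{-j}.$$

*Case 1, with $1<p_0<\infty$.* Take $p_j=p_0$, $\tau_j=2^{-j}$ and $\delta_j=2^{-j^2}$. Then $\epsilon\in\ell^{p_0}$. For $p<p_0$ we have $\|u_j\|_p^p\ge\delta_j^{p-p_0}\tau_j^{p_0}\to\infty$. Thus $\epsilon$ lies in no $\ell^p$ with $p<p_0$, and hence in no $\ell^{p,\infty}$ with $p<p_0$.

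*Case 2.* Take $p_j=p_0+1/j$ and $\tau_j=2^{-j}$. Then $\epsilon\in\ell^p$ for every $p>p_0$. Integrating the distribution function gives
$$\|u_j\|_{p_j}^{p_j}\le jp_j\,\delta_j^{1/j}\,\|u_j\|_{p_0,\infty}^{p_0}.$$
A small enough $\delta_j$ therefore forces $\|u_j\|_{p_0,\infty}\ge j$. So $\epsilon\notin\ell^{p_0,\infty}$.

*Case 3, with $p_0>1$.* Take $p_j=p_0$, $\tau_j=1$ and $\delta_j=(R'_{j-1})^{-1/p_0}$. Then $\epsilon\notin\ell^{p_0}$, while $\epsilon-\sum_ju_j\in\ell^{p_0}$.

We bound the weak norm as in [K2, Lemma 1]. Given $\lambda>0$, let $u_j$ be the last block with an entry greater than $\lambda$, if there is one. Then $\lambda<\delta_j$, so
$$\Big|\Big\{\sum_iu_i>\lambda\Big\}\Big|\le R'_{j-1}+(2/\lambda)^{p_0}\le(1+2^{p_0})\lambda^{-p_0}.$$
Thus $\epsilon\in\ell^{p_0,\infty}$.

In each case Proposition 8 gives the required pair. ∎

## 5. Proof of Theorem 3

Write $G=\mathcal R\rtimes\mathbb Z$, with $(x,m)(x',m')=(x+t^mx',m+m')$. For the lamplighter group, $\mathcal R=\mathbb F_2[t^{\pm1}]$ and we set $q=2$. For $BS(1,q)$, $\mathcal R=\mathbb Z[1/q]$ and $t=q$. Let $z(x,m)=m$ be the height.

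Fix $S$. We will show that there is $\gamma\in(0,\infty)$ such that, for $g$ uniform in $B_n$,
$$|z(g)|/n\longrightarrow1/\gamma\quad\text{in probability}.\tag{9}$$
The theorem then follows from Lemma 4. Take $X$ to be a point, let $g$ act as translation by $z(g)$, and put $n_r=\lfloor\gamma rN\rfloor$ with $N$ large.

An $S$-word is a walk on $\mathbb Z$ with steps of size at most some integer $D$. A step $(x_s,z_s)$ from height $i$ *contributes* $t^ix_s$, and the first coordinate of the product is the sum of the contributions. We use two elementary facts.

* A displacement $m$ with zero contribution costs $O(|m|)$.
* The total contribution of $f$ steps starting in $[i-R,i+R]$ can be produced by a closed walk at $i$ of length $O(R+1+\log(1+f))$. This follows by expansion in base $t$.

**Step 1: a geodesic visits each height a bounded number of times.** Fix a geodesic and a height $i$. Let $f(R)$ count its steps starting in $I=[i-R,i+R]$, where $R\ge D$. Suppose $f(R)>0$, and delete these steps.

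Apart from an initial and a final piece, at most $f(R+D)-f(R)$ pieces remain. Each of them starts and ends within $D$ of a single endpoint of $I$. At bounded cost, turn each into a loop at that endpoint with the same contribution.

Now follow the initial piece, all the lower loops, all the upper loops, a loop restoring the deleted contribution, and the final piece. The connecting moves cost $O(R)$. The new word represents the same element, so minimality gives
$$f(R)\le C\big(f(R+D)-f(R)+R+\log(1+f(R))\big).$$
After absorbing the logarithm, this becomes $f(R)\le\theta f(R+D)+R$, with $\theta<1$ depending only on $S$. This also holds if $f(R)=0$. Since $f$ is bounded, iteration gives $f(D)\le D(1-\theta)^{-2}$.

**Step 2: length is almost additive on digit strings.** For $u\in\{0,\dots,q-1\}^m$, put $[u]=\sum_{i<m}u_it^i$. Let $\ell(u)$ be the length of $([u],m)$, so that $m/D\le\ell(u)\le Cm$. We claim that
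$$\ell(u)+\ell(v)-C\le\ell(uv)\le\ell(u)+\ell(v).\tag{10}$$
The upper bound is immediate.

For the lower bound, let $m'$ be the number of digits of $v$ and take a geodesic for $([uv],m+m')$. Separate the steps starting below $m$ from the other steps. By Step 1, each class consists of boundedly many runs. Rejoining the runs in each class gives words for elements $(x_1,m)$ and $(x_2,m')$ of total length at most $\ell(uv)+C$, where $x_1+t^mx_2=[uv]$.

The element
$$y=t^{-m}(x_1-[u])=[v]-x_2$$
lies in a fixed finite set. In $\mathbb F_2[t^{\pm1}]$, the first expression bounds its exponents above and the second bounds them below. In $\mathbb Z[1/q]$, the first bounds its absolute value, by Step 1, and the second bounds its denominator. Multiplying the two elements by $(\mp y,0)$, on the right and on the left respectively, proves (10).

**Step 3: differentiability of the pressure.** This is the usual argument for almost multiplicative weights; compare [FL]. Let $h=\lim n^{-1}\log|B_n|>0$, so that $e^{hn}\le|B_n|\le e^{hn+o(n)}$. For $0\le s\le2h$, put
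$$Z_m(s)=\sum_{|u|=m}e^{-s\ell(u)}.$$
By (10), $\log Z_m(s)=m\Psi(s)+O(1)$ uniformly, for a convex function $\Psi$. Also $\Psi(h)\le0$, because $Z_m(h)\le\sum_{l\le Cm}|B_l|e^{-hl}=e^{o(m)}$.

The probability measures $\mu_m(u)=e^{-h\ell(u)}/Z_m(h)$ satisfy $\mu_{m+m'}(uv)\asymp\mu_m(u)\mu_{m'}(v)$. Averaging over shifts and passing to a limit gives a shift-invariant probability measure $\mu$ on infinite digit strings. It gives the cylinder of $u$ mass $\asymp\mu_{|u|}(u)$.

If $A$ is shift-invariant, it follows that $\mu(A'\cap A)\ge c\mu(A')\mu(A)$ for all cylinders $A'$, and hence for all Borel $A'$. Taking $A'=A^c$ shows that $\mu$ is ergodic. By Kingman's subadditive ergodic theorem, $\ell(u)/m$ tends in $\mu_m$-probability to a constant $\gamma\ge1/D$.

Consequently $Z_m(h+\tau/m)/Z_m(h)\to e^{-\tau\gamma}$ for each real $\tau$. The one-sided derivatives of $\Psi$ therefore satisfy $|\tau|\,|\Psi'_\pm(h)+\gamma|\le C$, with the sign of $\tau$. Letting $\tau\to\pm\infty$ gives $\Psi'(h)=-\gamma$.

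**Step 4: overshooting is rare.** Inversion reverses heights, so it suffices to consider $g\in B_n$ with $m=z(g)\ge0$. Fix a geodesic for each such $g$, and fix $\delta>0$. Say that $g$ *overshoots* if its geodesic leaves $[-\delta n,m+\delta n]$.

Split such a geodesic at a point outside this interval. There is an interval of at least $\delta n$ integers, each of which is approached within $D$ by both parts. Choose a subset $J$ of that interval of size $l=\lfloor\kappa n\rfloor$, where $0<\kappa<\delta$. Add the contribution $\sum_{i\in J}t^i$ in the first part and subtract it in the second. Each modification costs at most $Cl$.

The resulting pair of group elements determines $g$, as their product, and then determines $J$. Thus the number of overshooting elements is at most
$$(\kappa/\delta)^l\sum_{i=0}^n|B_{i+Cl}||B_{n-i+Cl}|\le\big(e^{2Ch}\kappa/\delta\big)^le^{hn+o(n)}.$$
For small $\kappa$, this is $o(|B_n|)$.

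**Step 5: concentration.** If $g$ does not overshoot and $n$ is large, expansion in base $t$ gives $g=g'([u],m)g''$, where $u$ has $m$ digits and $|g'|,|g''|\le C\delta n$. Then $\ell(u)\le n+2C\delta n$. So for each $s\in[0,2h]$, the number of these elements at height $m$ is at most
$$\exp\big(C'\delta n+sn+m\Psi(s)+O(1)\big).$$

Fix $\varepsilon>0$ and consider $m\le Dn$ with $|n-\gamma m|\ge\varepsilon n$. By Step 3, for a small $\beta>0$ depending only on $\varepsilon$ and $S$, one of the choices $s=h\pm\beta$ gives
$$sn+m\Psi(s)\le hn-\beta\varepsilon n/2.$$
Choose $\delta<\beta\varepsilon/(4C')$ and sum over these $m$. The total is $o(|B_n|)$. Together with Step 4, this proves (9). ∎

## References

[BE1] L. Bartholdi, A. Erschler, *Growth of permutational extensions*, Invent. Math. 189 (2012); arXiv:1011.5266.

[BE2] L. Bartholdi, A. Erschler, *Imbeddings into groups of intermediate growth*, Groups Geom. Dyn. 8 (2014).

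[BZ] J. Brieussel, T. Zheng, *Speed of random walks, isoperimetry and compression of finitely generated groups*, Ann. of Math. 193 (2021).

[F] K. Fujiwara, *Counterexamples to Hardy–Littlewood maximal inequalities on solvable groups*, arXiv:2610.08121.

[FL] D.-J. Feng, K.-S. Lau, *The pressure function for products of non-negative matrices*, Math. Res. Lett. 9 (2002).

[FN] K. Fujiwara, A. Nevo, *Hardy–Littlewood maximal operator on spaces with exponential volume growth*, arXiv:2505.07682.

[FTN] A. Figà-Talamanca, C. Nebbia, *Harmonic Analysis and Representation Theory for Groups Acting on Homogeneous Trees*, Cambridge University Press, 1991.

[H] P. de la Harpe, *Topics in Geometric Group Theory*, University of Chicago Press, 2000.

[K1] D. Kosz, *On relations between weak and strong type inequalities for maximal operators on non-doubling metric measure spaces*, Publ. Mat. 62 (2018).

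[K2] D. Kosz, *Boundedness properties of maximal operators on Lorentz spaces*, arXiv preprint, 2019.

[KP] M. Kassabov, I. Pak, *Groups of oscillating intermediate growth*, Ann. of Math. 177 (2013); arXiv:1108.0262.

[N] A. Nevo, *Pointwise ergodic theorems for actions of groups*, Handbook of Dynamical Systems 1B (2006); arXiv:math/0601222.

[NT] A. Naor, T. Tao, *Random martingales and localization of maximal inequalities*, J. Funct. Anal. 259 (2010); arXiv:0912.1140.

[OW] D. Ornstein, B. Weiss, *Ergodic theory of amenable group actions. I. The Rohlin lemma*, Bull. Amer. Math. Soc. 2 (1980).

[RT] R. Rochberg, M. Taibleson, *Factorization of the Green's operator and weak-type estimates for a random walk on a tree*, Publ. Mat. 35 (1991).
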